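\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\B}{\mathbf B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}

\title[The isoperimetric inequality without regularity theory]
{The isoperimetric inequality in Cartan--Hadamard manifolds
without regularity theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that bounded sets in a Cartan--Hadamard manifold of
any dimension $n\geq3$ obey the sharp Euclidean isoperimetric inequality,
and that only Euclidean balls attain it. Like the recent proof by OpenAI,
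ours passes through a sharp Sobolev inequality on the boundary of a
minimizing region. Here that inequality is derived directly on the reduced
boundary, from one first variation estimate and the Euclidean
Hardy--Littlewood--Sobolev inequality. No regularity theory for minimizing
regions is used, and no extremal function is constructed.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a Cartan--Hadamard manifold, so that $M$ is complete, simply
connected, and has no positive sectional curvatures. According to the
Cartan--Hadamard conjecture \cite{aubin,burago-zalgaller,gromov}, no region
of $M$ has less perimeter than a Euclidean ball of the same volume. Our
purpose is to give a short proof of this fact. We write $\B^n$ and
$\Sph^{n-1}$ for the unit ball and unit sphere of $\R^n$.

\begin{theorem}\label{thm:main}
Every bounded measurable set $\Omega\subset M^n$, $n\geq3$, with volume
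$|\Omega|>0$ and finite perimeter $|\Gamma|$ satisfies
\begin{equation}\label{eq:main}
\frac{|\Gamma|^n}{|\Omega|^{n-1}}\geq\frac{|\Sph^{n-1}|^n}{|\B^n|^{n-1}}.
\end{equation}
If equality holds, then $\Omega$ coincides, up to a null set, with a domain
isometric to a Euclidean ball.
\end{theorem}

The cases $n=2$, $3$, $4$ of the conjecture are due to Weil \cite{weil},
Kleiner \cite{kleiner}, and Croke \cite{croke}. Chen, Ghomi, and Wang
obtained Theorem~\ref{thm:main} for $n=5$ \cite{cgw5}, and then for
$3\leq n\leq9$ \cite{cgw}, with computer-certified inequalities in most of
these dimensions. OpenAI settled the conjecture in all dimensions, in two
ways \cite{openai1,openai2}. The first proof was extended by
Agnoletto--Da Silva--Nardulli--Resende \cite{adnr}, and the second was
streamlined and extended by Lytchak \cite{lytchak}. As in \cite{cgw}, the
heart of the matter is an area bound, which for smooth hypersurfaces of
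constant mean curvature (CMC) reads as follows. Mean curvature here is the
sum of the principal curvatures.

\begin{theorem}\label{thm:CMC}
Every smooth closed embedded hypersurface $\Gamma\subset M^n$, $n\geq3$,
with constant mean curvature $H>0$ satisfies
\begin{equation}\label{eq:CMC}
|\Gamma|\geq\Big(\frac{n-1}{H}\Big)^{n-1}|\Sph^{n-1}|.
\end{equation}
If equality holds, then the domain enclosed by $\Gamma$ is a Euclidean ball
of radius $(n-1)/H$.
\end{theorem}

The closest earlier work is \cite{openai1}, where \eqref{eq:CMC} comes from a
sharp Sobolev inequality on $\mathcal C^{1,1}$ hypersurfaces; see also
Case--Mengesha \cite{case-mengesha} and Chen--Ma \cite{chen-ma}. If that
inequality failed, concentration compactness would produce an extremal
function. This is ruled out by testing its second variation with a balanced
map to the sphere, a device which goes back to Hersch \cite{hersch} and
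Li--Yau \cite{li-yau}, and was applied to sharp Sobolev inequalities by
Frank--Lieb \cite{frank-lieb}. To reach \eqref{eq:main}, both \cite{cgw} and
\cite{openai1} then need the interior and obstacle regularity of
isoperimetric regions \cite{ghomi-spruck}, a bound on the dimension of their
singular sets, cutoffs around those sets, and the isoperimetric profile. The
proof in \cite{openai2,lytchak}, which covers CAT(0) spaces, does not need
smoothness. It uses instead an induction on dimension for metric currents,
rearrangement and a Yamabe problem on the support of an extremal cycle, and
a long monotonicity computation.

Two observations allow us to omit all of this machinery. The first is that
Hersch's device needs no extremal function, and works whatever measure
defines the critical norm. Once a small multiple of $\int w^2$ is added to
the energy, it shows that every minimizing sequence tends to zero in $L^2$
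(Lemma~\ref{lem:vanishing}). We may therefore take the critical norm over
just finitely many nearly flat compact pieces of the boundary, which every
set of finite perimeter possesses. The second observation is that on such
pieces the sharp constant for these sequences follows from the Euclidean
Hardy--Littlewood--Sobolev inequality, by superposing the supersolutions
already used in the first step (Section~\ref{sec:constant}). These two steps
are the contribution of this paper. The Sobolev strategy and the maps to the
sphere are those of \cite{openai1}, and other borrowed ideas are credited
where they occur.

Section~\ref{sec:basic} derives a first variation inequality for minimizing
regions. Section~\ref{sec:hardy} converts it to a Hardy inequality, which is
applied twice in Section~\ref{sec:sobolev} to obtain the Sobolev inequality.
Both theorems, with their equality cases, follow in Section~\ref{sec:proofs}.
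The results we quote are the Rauch and Hessian comparison theorems, the
textbook facts on perimeter listed in Section~\ref{sec:perimeter}, and Lieb's
inequality \eqref{eq:HLS} in Euclidean space.

\section{Basic Boundary Data}\label{sec:basic}

Put $m\coloneqq n-1\geq2$, and fix a closed geodesic ball $B\subset M$. A
function on $B$ is \emph{smooth} if it extends to a $\mathcal C^\infty$
function on $M$. Here we gather the classical facts that we need, and isolate
the one property of minimizing regions on which the proof rests.

\subsection{Distance functions}
For $z\in M$ set
$$
r_z\coloneqq\dist(z,\cdot),\qquad
\log_z\coloneqq\exp_z^{-1},\qquad
X_z\coloneqq\tfrac12\nabla r_z^2 .
$$
Then $r_z^2(p)$ and $\log_z(p)$ are smooth in $(z,p)$, and
$X_z(p)=-\log_p(z)$. By the Hessian and Rauch comparison theorems, every
tangent vector $\xi$ of $M$ satisfies
\begin{equation}\label{eq:comparison}
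\langle\nabla_\xi X_z,\xi\rangle\geq|\xi|^2,
\qquad
|d\log_z(\xi)|\leq|\xi| .
\end{equation}
In particular $B$ is convex.

\begin{lemma}\label{lem:center}
Let $\mu$ be a finite Borel measure on $B$, and $F$ be a smooth function on
$[0,\infty)$ with $F'>0$. If $z$ minimizes $\int F(r_z^2)\,d\mu$ among the
points of $B$, then
$$
V\coloneqq\int F'(r_z^2)\log_z\,d\mu=0 .
$$
\end{lemma}

\begin{proof}
The gradient at $z$ of the function being minimized is $-2V$. Since $z$ may
be moved within $B$ toward any $p\in B$, we have
$\langle V,\log_z(p)\rangle\leq0$. Integrating in $p$ against
$F'(r_z^2)\,d\mu$ gives $|V|^2\leq0$.
\end{proof}

\subsection{Sets of finite perimeter}\label{sec:perimeter}
For a set $\Omega\subset B$ of finite perimeter, let $\Gamma\subset B$ be its
reduced boundary and $\nu$ its outward unit normal. Areas $|K|$ of sets
$K\subset\Gamma$, and integrals over them, refer to the Hausdorff measure
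$\cH^m$; thus $|\Gamma|$ is the perimeter. For smooth functions $w$ and vector
fields $Z$ on $M$, we let $\nabla_\Gamma w$ be the projection of $\nabla w$ to
$\nu^\perp$, and $\diver_\Gamma Z$ be the trace of $\nabla Z$ over
$\nu^\perp$. The following facts hold for arbitrary sets of finite perimeter.

\begin{enumerate}
\item[(i)] A sequence of subsets of $B$ with bounded perimeters has a
subsequence converging in $L^1$, and perimeter is lower semicontinuous under
this convergence \cite[Ch.~12]{maggi}.

\item[(ii)] Under the flow of a smooth compactly supported field $Z$, the
initial derivatives of $|\Gamma|$ and $|\Omega|$ are
$\int_\Gamma\diver_\Gamma Z$ and $\int_\Gamma\langle Z,\nu\rangle$
\cite[Ch.~17]{maggi}.

\item[(iii)] The distributional gradient of the indicator function of
$\Omega$ is $-\nu\,\cH^m|_\Gamma$ \cite[Ch.~15]{maggi}. So this function is
almost everywhere constant on each connected open set which meets $\Gamma$ in
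zero area. In particular $|\Gamma|>0$ if $|\Omega|>0$.

\item[(iv)] $\Gamma$ is rectifiable \cite[Ch.~15]{maggi}. Hence, for each
$L>1$, almost all of $\Gamma$ is covered by countably many disjoint compact
sets $K_i\subset\Gamma$, each of which, with the distance of $M$, is
$L$-bi-Lipschitz equivalent to a subset of $\R^m$. Moreover, every Borel set
$K\subset\Gamma$ satisfies $|K\cap B_\rho(p)|/\rho^m\to|\B^m|$ as $\rho\to0$,
for almost every $p\in K$ \cite[3.2.18, 3.2.19]{federer}.
\end{enumerate}

Here $B_\rho(p)$ is the geodesic ball of radius $\rho$ about $p$. The
references treat $\R^n$; the statements pass to $M$ in the usual way, through
small charts in which the metric is as close to Euclidean as we please.

\begin{lemma}\label{lem:density}
Let $K\subset\Gamma$ be a Borel set, and $f\geq0$ be continuous on $B$. Then,
for almost every $p\in K$,
$$
\liminf_{t\downarrow0}\int_K\frac{t^2f}{(t^2+r_p^2)^{m/2+1}}\geq|\B^m|f(p).
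$$
\end{lemma}

\begin{proof}
Let $k(s)\coloneqq(1+s^2)^{-m/2-1}$. The integral in question is
$$
t^{-m}\int_Kk(r_p/t)f
=\int_0^\infty-k'(s)\Big(t^{-m}\int_{K\cap B_{st}(p)}f\Big)ds .
$$
By (iv), the expression in parentheses tends to $|\B^m|s^mf(p)$. Now apply
Fatou's lemma, and note that
$\int_0^\infty-k'(s)s^m\,ds=\int_0^\infty ms^{m-1}k(s)\,ds=1$, because the
last integrand is the derivative of $s^m(1+s^2)^{-m/2}$.
\end{proof}

\subsection{The radial inequality}
Let $\Omega\subset B$ have finite perimeter and positive volume. We say that
$\Omega$ satisfies the \emph{radial inequality} with constant $H>0$ if
\begin{equation}\label{eq:radial}
\int_\Gamma\diver_\Gamma(\varphi X_z)
\leq H\int_\Gamma\varphi\,\langle X_z,\nu\rangle
\end{equation}
for all $z\in B$ and all smooth $\varphi\geq0$ on $B$. If $\partial\Omega$ is
smooth with constant outward mean curvature $H$, then \eqref{eq:radial} holds
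with equality, by the divergence theorem. Our other examples are minimizers
of the \emph{deficit}
$$
\cD_\lambda(\Omega)\coloneqq|\Gamma|^{n/m}-n\lambda|\Omega|,\qquad\lambda>0 .
$$
This reduction follows the approach of Almgren \cite{almgren}, in the
one-sided radial form used in \cite{openai2,lytchak}.

\begin{lemma}\label{lem:minimizer}
The deficit $\cD_\lambda$ attains its minimum among the subsets of $B$ with
finite perimeter. A minimizer of positive volume satisfies the radial
inequality with $H=m\lambda|\Gamma|^{-1/m}$.
\end{lemma}

\begin{proof}
Volumes are bounded by $|B|$, so a minimizing sequence has bounded
perimeters, and (i) yields a minimizer. Given $z$ and $\varphi$, extend
$\varphi$ to $M$ with compact support and put $Z\coloneqq-\varphi X_z$. For
positive times, the flow of $Z$ moves each point of $B$ along the geodesic
segment which joins it to $z$. As $B$ is convex, it carries a minimizer
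$\Omega$ to competitors. Thus (ii) gives
$$
0\leq\frac nm|\Gamma|^{1/m}\int_\Gamma\diver_\Gamma Z
-n\lambda\int_\Gamma\langle Z,\nu\rangle,
$$
which is \eqref{eq:radial}.
\end{proof}

\section{The Hardy Inequality}\label{sec:hardy}

In this section and the next, $\Omega$ is any set which satisfies the radial
inequality with $H=m$, the value for the unit sphere. This normalization can
always be arranged by rescaling the metric. We begin by inserting a
particular weight in \eqref{eq:radial}. For $z\in B$ and $t>0$ put
$$
D=D_{z,t}\coloneqq t^2+r_z^2,\qquad h\coloneqq\langle X_z,\nu\rangle .
$$
Let $\eta\geq0$ be smooth on $B$, and $\varphi\coloneqq\eta D^{-m/2}$. We have
$\diver_\Gamma X_z\geq m$ by \eqref{eq:comparison}, and
$\langle\nabla_\Gamma D,X_z\rangle=2(r_z^2-h^2)$. Hence
$$
\diver_\Gamma(\varphi X_z)-m\varphi h
\geq m\eta\,\frac{t^2+h^2-hD}{D^{m/2+1}}
+\frac{\langle\nabla_\Gamma\eta,X_z\rangle}{D^{m/2}} .
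$$
The left side has nonpositive integral by \eqref{eq:radial}. Since
$4(h^2-hD)=(D-2h)^2-D^2$, we obtain
\begin{equation}\label{eq:basic}
\int_\Gamma\eta\,\frac{4t^2+(D-2h)^2}{D^{m/2+1}}
\leq\int_\Gamma\Big(\eta D^{1-m/2}
-\frac4m\,\frac{\langle\nabla_\Gamma\eta,X_z\rangle}{D^{m/2}}\Big).
\end{equation}

When $m=2$, this is all that Section~\ref{sec:proofs} will need. So assume
until then that $m\geq3$, and set
$$
q\coloneqq\frac{2m}{m-2},\qquad
E(\eta,w)\coloneqq\int_\Gamma\Big(\eta w
+\frac{q-2}{m}\langle\nabla_\Gamma\eta,\nabla_\Gamma w\rangle\Big),
\qquad E(w)\coloneqq E(w,w).
$$
As $q-2=4/(m-2)$ and $\nabla D^{1-m/2}=-(m-2)D^{-m/2}X_z$, the right side of
\eqref{eq:basic} equals $E(\eta,D^{1-m/2})$. Thus $D^{1-m/2}$ is a positive
supersolution for $E$, and so is any superposition of these functions. The
classical ground state substitution now gives:

\begin{proposition}[Hardy inequality]\label{prop:hardy}
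Let $\sigma$ be a nonzero finite Borel measure on $B$, let $t>0$, and put
$$
u_t\coloneqq\int D_{z,t}^{1-m/2}\,d\sigma(z),\qquad
v_t\coloneqq\int4t^2D_{z,t}^{-1-m/2}\,d\sigma(z).
$$
Then every smooth function $w$ on $B$ satisfies
$$
\int_\Gamma\frac{v_t}{u_t}\,w^2\leq E(w).
$$
\end{proposition}

\begin{proof}
The function $u_t$ is smooth and positive. Dropping $(D-2h)^2$ from
\eqref{eq:basic} and integrating in $z$, we get
$\int_\Gamma\eta v_t\leq E(\eta,u_t)$ for every smooth $\eta\geq0$. For
$\eta=w^2/u_t$,
$$
\langle\nabla_\Gamma\eta,\nabla_\Gamma u_t\rangle
=|\nabla_\Gamma w|^2
-\Big|\nabla_\Gamma w-\frac w{u_t}\nabla_\Gamma u_t\Big|^2,
$$
and therefore $E(\eta,u_t)\leq E(w)$.
\end{proof}

\section{The Sobolev Inequality}\label{sec:sobolev}

Here we prove the main estimate, which is the counterpart for reduced
boundaries of \cite[Thm.~3.1]{openai1}. We will use
Proposition~\ref{prop:hardy} first with $\sigma$ a point mass, and then with
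$\sigma$ spread over $\Gamma$.

\begin{theorem}\label{thm:sobolev}
Let $m\geq3$, and let $\Omega$ satisfy the radial inequality with $H=m$. Then
every positive smooth function $w$ on $B$ satisfies
\begin{equation}\label{eq:sobolev}
E(w)\geq|\Sph^m|^{2/m}\Big(\int_\Gamma w^q\Big)^{2/q}.
\end{equation}
\end{theorem}

\subsection{Balanced maps}
The maps in the next lemma are those of \cite{openai1}, where they are
balanced by means of Brouwer's theorem. We balance them by minimizing a
potential, as for the conformal barycenter of Douady--Earle
\cite{douady-earle}.

\begin{lemma}\label{lem:balance}
For every Borel probability measure $\mu$ on $B$ without atoms, there are
smooth functions $\Phi_0,\dots,\Phi_n$ on $B$ such that
$$
\sum_i\Phi_i^2=1,\qquad\int\Phi_i\,d\mu=0,\qquad
\sum_iE(w\Phi_i)\leq(q-1)E(w)
$$
for all smooth $w$.
\end{lemma}

\begin{proof}
For $z\in B$ and $t>0$, let $\Phi_i$ be the components, in an orthonormal
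basis of $T_zM\oplus\R$, of
$$
\Phi\coloneqq\frac{\big(2t\log_z,\ t^2-r_z^2\big)}{t^2+r_z^2}.
$$
This is $\log_z/t$ followed by inverse stereographic projection, whose
conformal factor at $y$ is $2/(1+|y|^2)$. So $|\Phi|=1$, and
\eqref{eq:comparison} gives $|d\Phi(\xi)|\leq2t|\xi|/D$. Consequently
$$
\sum_i|\nabla_\Gamma(w\Phi_i)|^2
=|\nabla_\Gamma w|^2+w^2\sum_i|\nabla_\Gamma\Phi_i|^2
\leq|\nabla_\Gamma w|^2+m\,\frac{4t^2}{D^2}\,w^2 .
$$
If $\sigma$ is the point mass at $z$, then $v_t/u_t=4t^2/D^2$. Hence, by
Proposition~\ref{prop:hardy},
$$
\sum_iE(w\Phi_i)\leq E(w)+(q-2)\int_\Gamma\frac{4t^2}{D^2}\,w^2\leq(q-1)E(w).
$$

It remains to choose $z$ and $t$. On $B\times(0,\infty)$ consider
$$
G(z,t)\coloneqq\int\ln\Big(t+\frac{r_z^2}{t}\Big)d\mu\geq\ln t .
$$
Since $B$ is compact and $\mu$ has no atoms, there is $\rho>0$ with
$\mu(B_\rho(z))\leq1/4$ for all $z\in B$. For $t\leq\rho$ it follows that
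$G(z,t)\geq\frac14\ln t+\frac34\ln(\rho^2/t)$. Thus $G\to\infty$, uniformly in
$z$, as $t\to0$ or $t\to\infty$, and $G$ has a minimum point $(z,t)$. There
Lemma~\ref{lem:center} gives $\int D^{-1}\log_z\,d\mu=0$, while
$\partial_tG=0$ gives $\int D^{-1}(t^2-r_z^2)\,d\mu=0$. So
$\int\Phi\,d\mu=0$.
\end{proof}

\subsection{Minimizing sequences}
Let $\mu$ be a probability measure, $|\phi|\leq1$, and $\int\phi\,d\mu=0$.
By Taylor's formula,
\begin{equation}\label{eq:taylor}
\Big(\int(1+s\phi)^q\,d\mu\Big)^{2/q}
\geq1+(q-1)s^2\int\phi^2\,d\mu-C|s|^3
\qquad\text{for }|s|\leq\tfrac12,
\end{equation}
where $C$ depends only on $q$. This uniformity lets us take second variations
along a minimizing sequence. Given $\delta>0$ and a Borel set
$K\subset\Gamma$ with $|K|>0$, call $w$ \emph{admissible} if it is smooth and
positive on $B$ and $\int_Kw^q=1$. Put
$$
E_\delta(w)\coloneqq E(w)+\delta\int_\Gamma w^2,\qquad
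Y\coloneqq\inf\big\{E_\delta(w):w\text{ is admissible}\big\}\in[0,\infty).
$$

\begin{lemma}\label{lem:vanishing}
If $w_j$ are admissible and $E_\delta(w_j)\to Y$, then
$\int_\Gamma w_j^2\to0$.
\end{lemma}

\begin{proof}
Let $w$ be admissible, and apply Lemma~\ref{lem:balance} to
$\mu\coloneqq w^q\,\cH^m|_K$. Then
\begin{equation}\label{eq:gain}
\sum_iE_\delta(w\Phi_i)\leq(q-1)E_\delta(w)-(q-2)\,\delta\int_\Gamma w^2 .
\end{equation}
For $0<s\leq1/2$ the functions $w\pm sw\Phi_i$ are positive. By the
parallelogram law, the definition of $Y$, and \eqref{eq:taylor},
\begin{align*}
E_\delta(w)+s^2E_\delta(w\Phi_i)
&=\tfrac12E_\delta(w+sw\Phi_i)+\tfrac12E_\delta(w-sw\Phi_i)\\
&\geq Y\Big(1+(q-1)s^2\int\Phi_i^2\,d\mu-Cs^3\Big).
\end{align*}
Sum over $i=0,\dots,n$, divide by $s^2$, and use \eqref{eq:gain} to get
$$
(q-2)\,\delta\int_\Gamma w^2
\leq\Big(\frac{n+1}{s^2}+q-1\Big)\big(E_\delta(w)-Y\big)+(n+1)CYs .
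$$
Now take $w=w_j$, let $j\to\infty$, and then let $s\to0$.
\end{proof}

\subsection{The sharp constant}\label{sec:constant}
Let $q'\coloneqq q/(q-1)=2m/(m+2)$. The sharp Hardy--Littlewood--Sobolev
inequality of Lieb \cite{lieb}, for the Newtonian kernel, states that
\begin{equation}\label{eq:HLS}
\int_{\R^m\times\R^m}\frac{f(x)f(y)}{|x-y|^{m-2}}\,dx\,dy
\leq\frac{4|\B^m|}{|\Sph^m|^{2/m}}\,\|f\|_{q'}^2
\end{equation}
for all nonnegative $f\in L^{q'}(\R^m)$. This case of Lieb's theorem is the
dual form of the Aubin--Talenti inequality in $\R^m$ \cite{aubin,talenti}.

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Fix $\delta>0$ and $L>1$, take the compact sets $K_i$ of (iv), and let
$K\coloneqq K_1\cup\dots\cup K_N$, with $N$ so large that $|K|>0$. It suffices
to show that
\begin{equation}\label{eq:Y}
Y\geq L^{-4m}|\Sph^m|^{2/m}.
\end{equation}
Indeed, every positive smooth $w$ then satisfies
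$E_\delta(w)\geq L^{-4m}|\Sph^m|^{2/m}(\int_Kw^q)^{2/q}$, and
\eqref{eq:sobolev} follows by letting $\delta\to0$, $N\to\infty$, and finally
$L\to1$.

Let $w$ be admissible, and define
$$
f\coloneqq w^{q-1},\qquad P(p)\coloneqq\int_K r_p^{2-m}f .
$$
We estimate $\int_KfP$ from above and below. Transplanting \eqref{eq:HLS} to
$K_i$ costs a factor of at most $L^{m-2}$ for the kernel, $L^{2m}$ for the two
measures, and $L^{m+2}$ for the squared norm, or $L^{4m}$ in all. Since
$f^{q'}=w^q$ and $2/q'>1$,
$$
\sum_{i\leq N}\|f\|_{L^{q'}(K_i)}^2
=\sum_{i\leq N}\Big(\int_{K_i}w^q\Big)^{2/q'}\leq1 .
$$
The sets $K_1,\dots,K_N$ are compact and disjoint, so between different ones
the kernel is bounded by a constant $C_K$ independent of $w$. Hence
\begin{equation}\label{eq:upper}
\int_KfP\leq L^{4m}\frac{4|\B^m|}{|\Sph^m|^{2/m}}
+C_K\Big(\int_Kw^{q-1}\Big)^2 .
\end{equation}
In particular $0<P<\infty$ almost everywhere on $K$.

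Next apply Proposition~\ref{prop:hardy} with $\sigma\coloneqq f\,\cH^m|_K$.
Then $u_t\leq P$, and Lemma~\ref{lem:density} gives
$\liminf_{t\downarrow0}v_t\geq4|\B^m|f$ almost everywhere on $K$. So Fatou's
lemma yields $E(w)\geq4|\B^m|\int_Kw^2f/P$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
E_\delta(w)\int_KfP
\geq4|\B^m|\int_K\frac{w^2f}{P}\int_KfP
\geq4|\B^m|\Big(\int_Kwf\Big)^2=4|\B^m| .
\end{equation}

Finally let $w_j$ be admissible with $E_\delta(w_j)\to Y$. By
Lemma~\ref{lem:vanishing}, $w_j\to0$ in $L^2(K)$, hence in $L^1(K)$. As
$\int_Kw_j^q=1$ and $1<q-1<q$, H\"older's inequality gives
$\int_Kw_j^{q-1}\to0$. Thus \eqref{eq:upper} and \eqref{eq:lower} yield in the
limit $YL^{4m}|\Sph^m|^{-2/m}\geq1$, which is \eqref{eq:Y}.
\end{proof}

\begin{note}
The energy above is always integrated over all of $\Gamma$, where the radial
inequality is available. Only the $L^q$ norm is restricted to $K$. So no
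function is ever cut off near $\Gamma\setminus K$, and this set needs only to
have small area, rather than small capacity. That is why rectifiability can
take the place of regularity.
\end{note}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:CMC}}
\label{sec:proofs}

Both theorems will follow from the next result.

\begin{proposition}\label{prop:area}
If $\Omega\subset B$ satisfies the radial inequality with constant $H$, then
\eqref{eq:CMC} holds. In the case of equality there are a point $o\in M$ and
an open ball $U\subset T_oM$ of radius $m/H$, not necessarily centered at the
origin, such that $\Omega=\exp_o(U)$ up to a null set.
\end{proposition}

To prove this, rescale so that $H=m$. We show that $|\Gamma|\geq|\Sph^m|$, and
that in the case of equality some $\log_o$ maps almost all of $\Gamma$ into
the boundary of a unit ball $U\subset T_oM$. This is enough. Indeed, by (iii),
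the indicator function of $\Omega$ is then almost everywhere constant on each
of the two components of $M\setminus\exp_o(\partial U)$. Since $\Omega$ is
bounded and has positive volume, it must agree with $\exp_o(U)$.

\subsection{Dimension 3}
For $m=2$ we use the monotonicity argument for the Willmore energy
\cite{simon,schulze}, and treat equality as in \cite{cgw,openai1}. Take
$\eta=1$ and $z\in\Gamma$ in \eqref{eq:basic}, and let $t\to0$. By
Lemma~\ref{lem:density} and Fatou's lemma, for almost every $z\in\Gamma$,
$$
4\pi+\int_\Gamma\Big(1-\frac{2\langle X_z,\nu\rangle}{r_z^2}\Big)^2
\leq|\Gamma| .
$$
So $|\Gamma|\geq|\Sph^2|$. If equality holds, then
$2\langle X_z(p),\nu(p)\rangle=r_z^2(p)$ for almost every pair
$(z,p)\in\Gamma\times\Gamma$. As $X_z(p)=-\log_p(z)$, this says that
$|\log_p(z)+\nu(p)|=1$. By Fubini's theorem there is a point $p$ for which the
last equation holds for almost every $z$. Take $o\coloneqq p$, and let $U$ be
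the unit ball centered at $-\nu(p)$.

\subsection{Dimensions 4 and higher}
For $m\geq3$, take $w=1$ in \eqref{eq:sobolev}. Since $2/q=1-2/m$, we get
$|\Gamma|\geq|\Sph^m|$.

Suppose that equality holds. As in \cite{openai1}, we use the eigenvalue
argument of Reilly \cite{reilly} and Heintze \cite{heintze}. Let $\mu$ be the
normalized area measure of $\Gamma$, so that \eqref{eq:sobolev} reads
$E(w)\geq|\Gamma|(\int w^q\,d\mu)^{2/q}$. If $\phi$ is smooth on $B$ and
$\int_\Gamma\phi=0$, then $E(1+s\phi)=|\Gamma|+s^2E(\phi)$. Applying
\eqref{eq:taylor} to a small multiple of $\phi$ and letting $s\to0$, we find
that $E(\phi)\geq(q-1)\int_\Gamma\phi^2$, that is,
$$
\int_\Gamma|\nabla_\Gamma\phi|^2\geq m\int_\Gamma\phi^2 .
$$
Let $o$ minimize $\int_\Gamma r_o^2$ over $B$. By Lemma~\ref{lem:center}, the
components $\phi_1,\dots,\phi_n$ of $\log_o$ in an orthonormal basis have mean
zero on $\Gamma$. Moreover $\sum_i\phi_i^2=r_o^2$, and
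$\sum_i|\nabla_\Gamma\phi_i|^2\leq m$ by \eqref{eq:comparison}. Hence
$\int_\Gamma r_o^2\leq|\Gamma|$. On the other hand, \eqref{eq:comparison} and
\eqref{eq:radial} with $\varphi=1$ give
$|\Gamma|\leq\int_\Gamma\langle X_o,\nu\rangle\leq\int_\Gamma r_o$. Therefore
$$
\int_\Gamma(r_o-1)^2\leq|\Gamma|-2|\Gamma|+|\Gamma|=0,
$$
and we may take $U$ to be the unit ball about the origin of $T_oM$. This
proves Proposition~\ref{prop:area}.

\subsection{The isoperimetric and CMC inequalities}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $B$ to contain $\Omega$, and put $\lambda_0\coloneqq|\Sph^m|^{1/m}$.
Since $|\Sph^m|=n|\B^n|$, inequality \eqref{eq:main} says that
$\cD_{\lambda_0}(\Omega)\geq0$. If it fails, then $\cD_\lambda(\Omega)<0$ for
some $0<\lambda<\lambda_0$. Let $\Omega^*$ be a minimizer of $\cD_\lambda$, as
in Lemma~\ref{lem:minimizer}, with reduced boundary $\Gamma^*$. Its deficit is
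negative, so its volume is positive, and it satisfies the radial inequality
with $H=m\lambda|\Gamma^*|^{-1/m}$. Now Proposition~\ref{prop:area} gives
$$
|\Gamma^*|\geq\Big(\frac mH\Big)^m|\Sph^m|
=\Big(\frac{\lambda_0}{\lambda}\Big)^m|\Gamma^*|>|\Gamma^*| ,
$$
a contradiction. So \eqref{eq:main} holds for all bounded sets of finite
perimeter and positive volume.

If $\Omega$ attains equality, then it minimizes $\cD_{\lambda_0}$. By
Lemma~\ref{lem:minimizer} it satisfies the radial inequality with
$H=m\lambda_0|\Gamma|^{-1/m}$, and for this $H$ equality holds in
\eqref{eq:CMC}. Thus $\Omega=\exp_o(U)$ up to a null set, with $U$ as in
Proposition~\ref{prop:area}. As $|\Gamma|=|\partial U|$, inequality
\eqref{eq:main} gives $|\Omega|\leq|U|$. But by \eqref{eq:comparison} all
singular values of $d\exp_o$ are at least $1$. Being continuous, they must all
equal $1$ throughout $U$. So $\exp_o$ is a Riemannian isometry of $U$ onto its
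image. It also preserves distances, because it maps segments in $U$ to
geodesics of $M$, all of which are minimizing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CMC}]
We may assume that $\Gamma$ is connected, since \eqref{eq:CMC} for each of
several components gives strict inequality for their union. Then $\Gamma$
encloses a bounded domain $\Omega$, which we place in a ball $B$. At a point
of $\Gamma$ farthest from the center of $B$ the outward mean curvature is
positive, by \eqref{eq:comparison}; so it equals $H$ everywhere. Hence
$\Omega$ satisfies the radial inequality, and Proposition~\ref{prop:area}
gives \eqref{eq:CMC}. In the case of equality $\Omega=\exp_o(U)$ with
$|\Gamma|=|\partial U|$, and the last paragraph of the previous proof shows
that $\exp_o\colon U\to\Omega$ is an isometry.
\end{proof}

\end{document}
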